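\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathrm{pp}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\vac}{\mathrm{vac}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Asymptotic completeness of the semi-infinite $q$-boson system]
{Asymptotic completeness of $q$-boson and Heisenberg chains\\ with arbitrary boundary interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}


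\begin{abstract}
We prove asymptotic completeness for the semi-infinite $q$-boson system with an arbitrary local boundary interaction, for any number of particles and at all energies. The interaction need not be integrable or small and, in the presence of a mass term, it may create and annihilate particles. It follows that there is no singular continuous spectrum and that the scattering operator is unitary. The proof rests on the conservation of a current, and it applies equally to the ferromagnetic Heisenberg chains with any local impurity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
The $q$-boson system \cite{BIK} is an integrable model of interacting particles hopping on a one-dimensional lattice. Van Diejen and Emsiz determined its spectrum and scattering on the infinite lattice \cite{DE1} and, for integrable boundary interactions depending on two and four parameters, on the semi-infinite lattice \cite{DE2,DE3}. Their results rely on explicit Hall-Littlewood eigenfunctions. The completeness theorems for the Heisenberg chain \cite{BT,BCPS} rely in the same way on the Bethe Ansatz. For a general boundary interaction no such formulas are available; in the Heisenberg chain a single defect is observed to produce chaotic level statistics \cite{San}.

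Without integrability one faces the $n$-body problem of scattering theory. For Schr\"odinger operators in the continuum, asymptotic completeness was established by Sigal and Soffer \cite{SS}, Graf \cite{Gra} and Derezi\'nski \cite{Der}. These proofs use that the kinetic energy is quadratic. For other dispersion relations, and on the lattice in particular, completeness beyond two particles is a long-standing problem \cite[Sec.~7.2]{BDN}, \cite{Kru}; see \cite{GS} for two magnons and \cite{BS} for a partial three-body result. Completeness is also known for localized perturbations of \emph{free} massive fields \cite{DG}, where the particles cease to interact once they have left the origin.

In the present paper we solve this problem for a class of interacting chains with an arbitrary local boundary interaction. The class contains the $q$-bosons for all $q>-1$ and the Heisenberg ferromagnets with anisotropy $\Delta\geq1$. Specifically, we show that for large times every state is a superposition of products of an eigenstate attached to the boundary and an outgoing solution of the infinite chain (Theorem \ref{main:thm}). To our knowledge, these are the first lattice systems with interacting bulk for which completeness is obtained for all particle numbers and energies without either exact solvability or a small coupling.

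The property of the bulk that replaces Galilean invariance is the existence of a nonnegative conserved density whose total current is again conserved (a self-conserved current, in the terminology of \cite{YS}). From it we build a monotone observable that detects a macroscopic gap between the particles (Section \ref{sec3}), and a virial identity that identifies the states of zero velocity (Section \ref{sec4}). The use of a smoothed maximum as a propagation observable is Graf's idea \cite{Gra} (cf. \cite{DyG} for an adaptation to field theory), and the overall scheme with an extended Hilbert space is that of Derezi\'nski and G\'erard \cite{DG}. In our observable the maximum is taken over smeared conserved densities, so the masses of the particles are operators and may be arbitrarily small.

\section{Semi-infinite chains with boundary interaction}\label{sec2}
Let $\mathfrak{h}=\bigoplus_{k\in\mathbb{N}}\mathfrak{h}_k$, $\mathbb{N}:=\{0,1,2,\ldots\}$, be the Hilbert space of one site. The $k$-particle subspaces $\mathfrak{h}_k$ are finite-dimensional, each has a fixed orthonormal basis, and $\mathfrak{h}_0=\mathbb{C}|0\rangle$. For $X\subset\mathbb{Z}$, the Fock space $\cH(X)$ has as orthonormal basis the \emph{configurations}: tensor products over $X$ of basis vectors, almost all equal to $|0\rangle$. We write $\vac$ for the empty configuration, $N_l$ for the number of particles at the site $l$, and $N$ for the total number. Spectral projections are denoted by $\one(\cdots)$, and $\re A:=(A+A^*)/2$.

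A \emph{density} $a=(a_l)_{l\in\mathbb{Z}}$ consists of the translates of a symmetric operator that acts on finitely many sites, commutes with $N$, and annihilates $\vac$. On the subspace $N\leq n$, the operators $\pm a_l$ are bounded by a multiple of the number of particles in the support of $a_l$, so $\|\sum_lf_la_l\|\leq C_n\sup_l|f_l|$ there. If $\sum_la_l=0$ then $a$ is a \emph{divergence}, i.e. $a_l=a'_l-a'_{l+1}$ for a density $a'$. Indeed, $a'_l:=\sum_{k\geq l}a_k=-\sum_{k<l}a_k$ acts on finitely many sites only. We write $a\preceq b$ when $b-a$ is the sum of a nonnegative density and a divergence.

The bulk hamiltonian is $H_0=\sum_lh_l$ on $\cH(\mathbb{Z})$, with $h$ a density. We make two hypotheses.
\begin{itemize}
\item[(H1)] There is a density $\mu\geq0$ such that $M:=\sum_l\mu_l=\alpha H_0+\alpha'N$ for some real $(\alpha,\alpha')\neq(0,0)$, and such that the total current $J:=i[H_0,\sum_ll\mu_l]$ commutes with $H_0$.
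\end{itemize}
Thus $H_0$, $M$, $J$ and $N$ commute, and there are densities $j$, $\tau$, $j^N$ with
\begin{equation}\label{cont}
i[H_0,\mu_l]=j_l-j_{l+1},\quad i[H_0,j_l]=\tau_l-\tau_{l+1},\quad i[H_0,N_l]=j^N_l-j^N_{l+1}
\end{equation}
and $J=\sum_lj_l$. Fix $r$ such that $\mu_l$ and $\mu_k$ have disjoint supports for $|l-k|>r$, and let $\mu^{(2)}_l:=\sum_{|k-l|\leq r}\re\mu_l\mu_k$. We think of $\mu$ as a mass density. The second hypothesis says that light particles are slow.
\begin{itemize}
\item[(H2)] For all $n$ and $\varepsilon>0$ there is a $C>0$ such that, on the subspace $N\leq n$,
\[
\pm j\preceq\varepsilon\mu+C\mu^{(2)},\qquad\pm\tau\preceq\varepsilon\mu+C\mu^{(2)},\qquad\pm j^N\preceq\varepsilon N+C\mu .
\]
\end{itemize}

The basic example is the $q$-boson system. Here $\mathfrak{h}_k=\mathbb{C}|k\rangle$ and $\beta|k\rangle=[k]^{1/2}|k-1\rangle$, where $[k]:=1+q+\cdots+q^{k-1}$ and $q>-1$, and
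\begin{equation}\label{qb}
h_l=\beta_{l+1}^*\beta_l+\beta_l^*\beta_{l+1}+\kappa N_l\qquad(\kappa\in\mathbb{R}).
\end{equation}

\begin{proposition}[Conserved $q$-boson current]\label{qb:prp}
The $q$-boson system \eqref{qb} satisfies \textup{(H1)} and \textup{(H2)} with $\mu_l=N_l$.
\end{proposition}

\begin{proof}
With $Q:=\sum_l\beta_{l+1}^*\beta_l$ one has $H_0=Q+Q^*+\kappa N$ and $J=i(Q^*-Q)$. Since $[k+1]=1+q[k]$,
\[
[Q,Q^*]=\sum_l\bigl([N_{l+1}][N_l+1]-[N_l][N_{l+1}+1]\bigr)=\sum_l\bigl([N_{l+1}]-[N_l]\bigr)=0 ,
\]
which gives (H1). Hypothesis (H2) holds because $\mu_l^{(2)}\geq N_l$, while every density obeys $\pm a\preceq C_nN$ on the subspace $N\leq n$.
\end{proof}

The Heisenberg chains are treated in Appendix \ref{appA}.

The semi-infinite system lives on $\cH:=\mathfrak{k}\otimes\cH(\mathbb{N})$. Here $\mathfrak{k}$ is a finite-dimensional space of impurity states (e.g. $\mathfrak{k}=\mathbb{C}$), whose basis vectors may be assigned particle numbers in $\mathbb{N}$ that are then included in $N$. The hamiltonian is
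\begin{equation}\label{H}
H=H_++V ,
\end{equation}
where $H_+$ is the compression of $H_0$ to $\cH(\mathbb{N})\subset\cH(\mathbb{Z})$, and the \emph{boundary interaction} $V$ is a symmetric operator acting on $\mathfrak{k}$ and finitely many sites. To keep the particle number under control, we assume one of the following.
\begin{itemize}
\item[(a)] \emph{Conserved case:} $V$ commutes with $N$.
\item[(b)] \emph{Massive case:} $C^{-1}N\leq H_0\leq CN$ for some $C>0$; the norms of $h_l$ and $\mu_l$ on the subspace $N\leq n$ grow at most polynomially in $n$; and $V$ is bounded and changes $N$ by at most a fixed amount.
\end{itemize}
In case (a) $H$ is a direct sum of bounded self-adjoint operators, and in case (b) it is self-adjoint on the domain of $N$. When written in an orthonormal basis, the self-adjoint hamiltonians of \cite{DE2} fall under case (a), with $V$ acting on the sites $0$ and $1$.

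\section{Ballistic decoupling}\label{sec3}
We let the semi-infinite chain and an infinite chain evolve side by side:
\[
\bH:=H\otimes1+1\otimes H_0\quad\text{on}\quad\cH\otimes\cH(\mathbb{Z}),\qquad\Phi_t:=e^{-it\bH}\Phi .
\]
In this section all densities are summed over the two chains. This preserves (H2), since the additional terms in $\mu^{(2)}$ are nonnegative. Let $\sE_\lambda:=\one(N\leq\lambda)$ in case (a) and $\sE_\lambda:=\one(\bH\leq\lambda)$ in case (b). Vectors in the range of some $\sE_\lambda$ will be called \emph{regular}, and similarly in $\cH$.

For $x>0$, let $S(x)$ be the unitary involution that exchanges the contents of the two chains at all sites $l\geq x$. For an interval $I$ we put $N_I:=\sum_{l\in I}N_l$.

\begin{proposition}[Decoupling]\label{dec:prp}
Let $\Phi$ be regular and let $u>0$ be such that
\begin{equation}\label{gap}
\lim_{w\downarrow0}\liminf_{t\to\infty}\|\one(N_{[(u-w)t,(u+w)t]}>0)\Phi_t\|=0 .
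\end{equation}
Then $e^{it\bH}S(ut)\Phi_t$ converges in norm as $t\to\infty$.
\end{proposition}

The proof occupies the rest of this section. We fix $u$, and $\lambda$ such that the given vector lies in the range of $\sE_{\lambda-1}$. The time $t$ is always assumed to be large.

\subsection{Reduction to a bounded number of particles}\label{sec31}
Let $\Pi=\Pi_t:=\one(N_{[ut/4,\infty)}\leq n)$. If $n$ is large enough, then for all $k$
\begin{equation}\label{apriori}
\|N^k\sE_\lambda\|<\infty,\qquad\|(1+N)^k(1-\Pi_t)\sE_\lambda\|=O(t^{-1/2}).
\end{equation}
This is trivial in case (a). In case (b), $\bH-V$ commutes with $N$ and dominates $C^{-1}N-C$. Hence $\|N^{k+1}\Phi\|\leq C_k(\|N^k\bH\Phi\|+\|(1+N)^k\Phi\|)$, and the first bound follows by induction. For the second we use that
\begin{equation}\label{syl}
\|Z\|\leq\|AZ-ZA'\|\qquad\text{if}\quad A\geq c+1,\quad A'\leq c,
\end{equation}
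as is seen from $Z=\int_0^\infty e^{-sA}(AZ-ZA')e^{sA'}\mathrm{d}s$. Let $\zeta_t:=\zeta(\sum_lf(l/t)N_l)$, where $f$ and $\zeta$ increase smoothly from $0$ to $1$ on $[u/8,u/4]$ and $[n-1,n]$, respectively. Then $[\bH,\zeta_t]\sE_\lambda=O(1/t)$. Apply Eq. \eqref{syl} with $Z=\zeta_t\sE_\lambda$, with $A'$ the restriction of $\bH$ to the range of $\sE_\lambda$, and with $A$ the compression of $\bH$ to the subspace $N\geq n-1$, which exceeds $\lambda+1$ for large $n$. It gives $(1-\Pi)\sE_\lambda=O(1/t)$, and the Cauchy-Schwarz inequality yields Eq. \eqref{apriori}.

All time-dependent observables $U$ below act on the sites $l\geq ut/4$ and commute with $N$, and hence with $V$ and $\Pi$. The same holds for their Heisenberg derivatives $\bD U:=\partial_tU+i[\bH,U]$. \emph{Operator estimates in this section are meant on the range of $\Pi$}, where at most $n$ particles are involved. On the complement we only use that, in case (b), $U$, $t\bD U$ and $t[\bH,U]$ are bounded by a polynomial in $N$ uniformly in $t$. This will be evident from their construction. By Eq. \eqref{apriori}, the complement then contributes $O(t^{-1/2})$ to the action of these three operators on the range of $\sE_\lambda$.

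We write $A\lesssim A'$ if $A\leq A'+Ct^{-\delta}$ for some $C,\delta>0$. A family $P\geq0$ is called \emph{integrable} if
\[
\int^\infty\langle\Pi\Phi_t,P\,\Pi\Phi_t\rangle\frac{\mathrm{d}t}{t}\leq C\|\Phi\|^2\qquad\text{for all }\Phi=\sE_\lambda\Phi .
\]
A family $A$ is called \emph{dominated} if $|\langle\phi,A\psi\rangle|\leq\|P^{1/2}\phi\|\|P^{1/2}\psi\|$ for some integrable $P$. This is the case when $\pm A\leq P$ or $A=O(t^{-\delta})$, and sums of dominated families are dominated.

\begin{lemma}[Convergence criterion]\label{crit:lem}
Let $U=O(1)$ be an observable as above.
\begin{itemize}
\item[(i)] If $U=U^*$ and $t\bD U\gtrsim P+A$, with $P\geq0$ and $A$ dominated, then $P$ is integrable.
\item[(ii)] If $t\bD U$ is dominated, then $e^{it\bH}U\Phi_t$ converges for all $\Phi=\sE_{\lambda-1}\Phi$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), integrate the derivative of the bounded function $\langle\Phi_t,U\Phi_t\rangle$. For (ii), integrate the derivative of $\langle\Phi'_t,U\Phi_t\rangle$, apply Cauchy-Schwarz, and take the supremum over unit vectors $\Phi'=\sE_\lambda\Phi'$. This shows that $\sE_\lambda e^{it\bH}U\Phi_t$ converges. The remainder $(1-\sE_\lambda)U\sE_{\lambda-1}$ vanishes in case (a), and it is $O(1/t)$ in case (b) by Eq. \eqref{syl}.
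\end{proof}

\subsection{Smeared densities}\label{sec32}
Let $f$ be a smooth real function of $s$ that vanishes for $s\leq u/2$ and is constant for large $s$. For a density $a$ we set $a(f):=\sum_lf(l/t)a_l$. If $a,a'\in\{\mu,j,N\}$ then $i[a_l,\sum_ka'_k]$ is a divergence, so summation by parts gives
\begin{equation}\label{comm}
[a(f),a'(\tilde f)]=\sum_l(f\tilde f)(l/t)\Bigl[a_l,\sum_ka'_k\Bigr]+O(1/t)=O(1/t).
\end{equation}
Similarly, by Eq. \eqref{cont} we have, up to $O(1/t)$,
\begin{equation}\label{der}
\begin{gathered}
t\bD\mu(f)=j(f')-\mu(sf'),\qquad t\bD j(f)=\tau(f')-j(sf'),\\
t\bD N(f)=j^N(f')-N(sf').
\end{gathered}
\end{equation}

Let $A=(A_1,\ldots,A_p)$ consist of real linear combinations of operators $\mu(f)$, $j(f)$, $N(f)$. Choose compact intervals containing their spectra for all large $t$, and call the product of these intervals the \emph{box}. For $F$ real and smooth, we cut $F$ off outside a neighborhood of the box and define through the Fourier inversion formula
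\[
F(A):=\re\int\hat F(k)\,e^{ik_1A_1}\cdots e^{ik_pA_p}\,\mathrm{d}k .
\]
On the range of $\Pi$ this does not depend on the cutoff. By Eq. \eqref{comm} and Duhamel's formula, $F\mapsto F(A)$ is multiplicative up to errors $O(1/t)$ controlled by finitely many derivatives, and it sends the coordinate functions to the $A_i$. If all $A_i$ are of the form $\mu(f)$, then Eqs. \eqref{comm} and \eqref{der} give in the same way the chain rule $t\bD F(A)=\sum_i(\partial_iF)(A)\,t\bD A_i+O(1/t)$. Finally,
\begin{equation}\label{pos}
F\geq0\ \text{on the box}\quad\Longrightarrow\quad F(A)\gtrsim0 .
\end{equation}
Indeed, near the box $F+\epsilon$ is the square of a smooth function whose derivatives are bounded by powers of $1/\epsilon$. Thus $F(A)\geq-\epsilon-C\epsilon^{-k}/t$ for some $k$, and we take $\epsilon=t^{-1/(k+1)}$.

We shall need two comparison inequalities. If $f,\omega\geq0$ have compact support and $\omega\geq1$ near $\supp f$, then
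\begin{equation}\label{compare}
\mu^{(2)}(f)\lesssim\re\mu(\omega)\mu(f),\qquad\mu(f)\lesssim\re\mu(\omega)N(f).
\end{equation}
For the first, Eq. \eqref{pos} allows us to decrease $\omega$ so that it equals $1$ near $\supp f$. The difference of the two sides is then a nonnegative combination of products $\mu_l\mu_k$ with disjoint supports. For the second, in each product $\mu_lN(f)$ we replace $f$ by the constant $f(l/t)$ on the support of $\mu_l$, at a total cost $O(1/t)$. The resulting product is at least $f(l/t)\mu_l$, because $\mu_l\geq0$ preserves the number of particles in its support and vanishes when there are none.

\subsection{A monotone observable}\label{sec33}
Let $0<w<u/8$, let $p$ be a large integer, and put $\sigma:=w/p$. Let $\varrho$ be the probability density proportional to $\exp(-1/(1-y^2))$ on $(-1,1)$. For $-1\leq i\leq p$, let $f_i$ be the convolution of the convex function
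\[
s\mapsto s-u+\max(|s-u|,i\sigma)
\]
with $(4/\sigma)\varrho(4s/\sigma)$. Then $f_{-1}=f_0$, and for $i\geq0$ the function $f_i''\geq0$ is supported where $\bigl||s-u|-i\sigma\bigr|\leq\sigma/4$. For $0\leq i<p$, the second difference
\[
\omega_i:=\tfrac2\sigma(f_{i+1}-2f_i+f_{i-1})
\]
is a mollification of $\frac2\sigma\bigl(\sigma-\bigl||s-u|-i\sigma\bigr|\bigr)_+$. Hence $\omega_i\geq0$, and $\omega_i\geq1$ near $\supp f_i''$. We set
\[
X_i:=\mu(f_i-f_0),\qquad W_i:=j(f_i')+\mu(f_i-sf_i'),\qquad Y_i:=W_i-W_0 .
\]
By Eq. \eqref{der}, up to $O(1/t)$,
\begin{equation}\label{DXW}
t\bD X_i=Y_i-X_i,\qquad t\bD W_i=R_i:=\tau(f_i'')-2j(sf_i'')+\mu(s^2f_i'').
\end{equation}

We have $\|X_i\|\leq C_0w$ with $C_0$ independent of $w$ and $p$, and we use $[-C_0w,C_0w]^p$ as the box for $X=(X_1,\ldots,X_p)$. With $K:=4+C_0/w$ and $x_{-1}=x_0:=0$, define the smooth convex function
\begin{equation}\label{g}
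g(x_1,\ldots,x_p):=\int\max_{0\leq i\leq p}\bigl(x_i-Ki^2\sigma^2+\sigma^2y_i\bigr)\prod_{i=0}^p\varrho(y_i)\,\mathrm{d}y_i .
\end{equation}
Let $g_i(x)$ be the probability that the maximum is attained at $i$. Then $\sum_{i=0}^pg_i=1$ and $g_i=\partial_ig$ for $i\geq1$. The functions $\gamma_i:=g_i^{1/2}$ are smooth: since $|\varrho^{(k)}|\leq C_{k,\epsilon}\varrho^{1-\epsilon}$, H\"older's inequality bounds every derivative of $g_i$ by a multiple of $g_i^{1-\epsilon}$, for any $\epsilon\in(0,1)$.

By the choice of $K$, $g_p$ vanishes near the box. If $i<p$ and $g_i(x)\neq0$, then comparison of the $i$th term in Eq. \eqref{g} with its neighbors shows that
\begin{equation}\label{ell}
\ell_i(x):=\tfrac2\sigma(x_{i+1}-2x_i+x_{i-1})\leq\eta:=(4K+12)\sigma .
\end{equation}
Notice that $\ell_i(X)=\mu(\omega_i)$, and that $\eta\to0$ as $p\to\infty$ with $w$ fixed. In words, an index $i$ can only be maximal when there is little mass near the corners of $f_i$.

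\begin{lemma}[Monotonicity]\label{mon:lem}
Let
\begin{align*}
\Gamma&:=\sum_{i=0}^p\gamma_i(X)W_i\gamma_i(X)+(g-x\cdot\nabla g)(X),\\
P_\Gamma&:=\sum_{i=0}^p\gamma_i(X)\mu(f_i'')\gamma_i(X)+\sum_{i,k=1}^p(Y_i-X_i)(\partial_i\partial_kg)(X)(Y_k-X_k).
\end{align*}
If $p$ is large enough, then $0\lesssim C^{-1}P_\Gamma\lesssim t\bD\Gamma\lesssim CP_\Gamma$ for some $C>0$.
\end{lemma}

\begin{proof}
By Eq. \eqref{DXW}, the chain rule, and the identity $\sum_{i=0}^p\nabla g_i=0$, the operator $t\bD\Gamma$ is given up to $O(1/t)$ by the formula for $P_\Gamma$ with $R_i$ in place of $\mu(f_i'')$. The Hessian term is $\gtrsim0$ by convexity and Eq. \eqref{pos}, and $\gamma_p(X)=0$. For $i<p$ we abbreviate $\gamma_i=\gamma_i(X)$. Then (H2) and Eqs. \eqref{pos}, \eqref{compare}, \eqref{ell} give
\[
\pm\gamma_i\tau(f_i'')\gamma_i\lesssim\re\gamma_i\bigl(\varepsilon+C_\varepsilon\ell_i(X)\bigr)\mu(f_i'')\gamma_i\lesssim(\varepsilon+C_\varepsilon\eta)\,\gamma_i\mu(f_i'')\gamma_i .
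\]
The same bound holds for $j(sf_i'')$, with $\mu(sf_i'')$ on the right. Choose first $\varepsilon$ and then $p$ so that $(\varepsilon+C_\varepsilon\eta)(1+4u)\leq u^2/8$. As $u/2\leq s\leq2u$ on $\supp f_i''$, we obtain
\[
\tfrac18u^2\,\gamma_i\mu(f_i'')\gamma_i\lesssim\gamma_iR_i\gamma_i\lesssim5u^2\,\gamma_i\mu(f_i'')\gamma_i .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{dec:prp}}\label{sec34}
Let $\tilde g$ be defined as in Eq. \eqref{g}, but with $\sigma^2$ added to the term $i=0$. Eq. \eqref{ell} and Lemma \ref{mon:lem} hold equally for $\tilde g$ and the associated $\tilde\Gamma$. Put
\[
b:=(\tilde g-g)/\sigma^2,\qquad G:=(\tilde\Gamma-\Gamma)/\sigma^2 .
\]
Then $0\leq b\leq1$, $b(0)=1$ (since $K\geq4$), and $\ell_0\leq\eta$ on $\supp b$. Moreover, up to $O(1/t)$,
\begin{equation}\label{G}
G=b(X)+\nabla b(X)\cdot(Y-X)=\bD\bigl(t\,b(X)\bigr).
\end{equation}

By Lemmas \ref{crit:lem} and \ref{mon:lem}, we have $\pm t\bD G\leq P$ for an integrable family of the form $P=C(P_\Gamma+P_{\tilde\Gamma})+C't^{-\delta}$. Thus $e^{it\bH}G\Phi_t$ converges. Integration of Eq. \eqref{G} shows that $e^{it\bH}b(X)\Phi_t$ equals its Ces\`aro mean up to $o(1)$, whence
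\begin{equation}\label{Gb}
\|(G-b(X))\Phi_t\|\to0 .
\end{equation}
We also note that $(t\bD G)Z$ and its adjoint are dominated whenever $Z=O(1)$ and $[Z,P]=O(1/t)$. Indeed, the formula $P^{1/2}=\frac1\pi\int_0^\infty P(P+y)^{-1}y^{-1/2}\mathrm{d}y$ gives $[Z,P^{1/2}]=O(t^{-1/2})$, so that $Z^*PZ\lesssim CP$.

The observable $G$ confines us to states with little mass near the site $ut$. We show next that light particles cannot linger there. Let $\varphi\geq0$ be smooth, supported in $|s-u|\leq\sigma/4$ and equal to $1$ for $|s-u|\leq\sigma/8$, and let $k(s):=\int_0^s\varphi$. By (H2) and Eqs. \eqref{der}, \eqref{compare},
\[
-t\bD N(k)\gtrsim\re\bigl(\tfrac u2-\varepsilon-C_\varepsilon\ell_0(X)\bigr)N(\varphi).
\]
We may assume that $\varepsilon+C_\varepsilon\eta\leq u/4$. Since $\ell_0\leq\eta$ on $\supp b$, Eqs. \eqref{pos} and \eqref{G} then give $-G\,(t\bD N(k))\,G\gtrsim\frac u4GN(\varphi)G$. The other two terms in $t\bD(GN(k)G)$ are dominated. By Lemma \ref{crit:lem}(i), therefore, $GN(\varphi)G$ is integrable.

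Let $\Theta:=\theta(N(\varphi))$, where $\theta$ decreases smoothly from $1$ to $0$ on $[\frac14,\frac12]$, and write $S=S(ut)$. On the range of $\Theta$ no particle lies within a distance $\sigma t/8$ of $ut$. Hence $S\Theta$ is differentiable in $t$, we have $\bD(S\Theta)=S\,\bD\Theta$, and $S\Theta$ commutes up to $O(1/t)$ with all smeared densities. The operator $t\bD\Theta$ is bounded. It is unchanged when multiplied on either side by $\one(N(\varphi)\geq\frac18)$, because each term of $\bH$ changes $N(\varphi)$ by $O(1/t)$. This projection commutes with $S$ and is at most $8N(\varphi)$, so $GS(t\bD\Theta)G$ and $G(t\bD\Theta)G$ are dominated. It follows that Lemma \ref{crit:lem}(ii) applies to both
\[
U:=GS\Theta G\quad\text{and}\quad U':=G\Theta G .
\]

By Eq. \eqref{Gb}, $U'\Phi_t=\Theta b(X)^2\Phi_t+o(1)$ and $U\Phi_t=SU'\Phi_t+o(1)$. The operator $\Theta b(X)^2$ has norm at most $1+o(1)$, and it is the identity on configurations without particles in $[(u-2w)t,(u+2w)t]$. Since $\|(U'-1)\Phi_t\|$ has a limit, we conclude that
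\[
\lim_{t\to\infty}\|(U-S)\Phi_t\|=\lim_{t\to\infty}\|(U'-1)\Phi_t\|\leq2\liminf_{t\to\infty}\|\one(N_{[(u-2w)t,(u+2w)t]}>0)\Phi_t\| .
\]
The right-hand side is arbitrarily small by Eq. \eqref{gap}, and $e^{it\bH}U\Phi_t$ converges. So $e^{it\bH}S\Phi_t$ satisfies the Cauchy criterion.\qed

\section{Bound states}\label{sec4}
A nonempty configuration on $\mathbb{Z}$ is determined by the position $x$ of its leftmost particle and by its \emph{shape}. Let $\cG=\bigoplus_{n\geq1}\cG_n$ be the $\ell^2$-space of shapes, graded by the particle number, and let $d$ denote the diameter of a shape. Upon Fourier transformation in $x$, the sum $A=\sum_la_l$ of a density becomes a family of operators $A(\xi)$ on $\cG$, $\xi\in\mathbb{T}:=\mathbb{R}/2\pi\mathbb{Z}$. On each $\cG_n$ this is a trigonometric polynomial with bounded coefficients, and its derivative is $A'=i[A,x]$. Moreover,
\[
\sum_ll\,a_l=xA+A^{\rel},
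\]
where $A^\rel$ is translation invariant. On $\cG_n$, the matrix $A^\rel(\xi)$ has boundedly many nonzero entries in each row and column; these entries are $O(1+d)$ and change $d$ by a bounded amount.

Let $Q$ be the sum of another density, with $[Q,A]=0$. Then $i[Q,a_l]$ is a divergence, so
\begin{equation}\label{boost}
\delta_aQ:=i\Bigl[Q,\sum_ll\,a_l\Bigr]=Q'A+i[Q,A^\rel]
\end{equation}
is again the sum of a density. For $f,f'\in\cG_n$ in the same eigenspace of $Q(\xi)$ we have the virial identity
\begin{equation}\label{virial}
\langle f',(\delta_aQ)(\xi)f\rangle=\langle f',Q'(\xi)A(\xi)f\rangle .
\end{equation}
To see this, let $\theta_L:=\theta(d/L)$ with $\theta$ as in Section \ref{sec34}. The operator $[Q,\theta_L]A^\rel$ and its mirror image $A^\rel[Q,\theta_L]$ are uniformly bounded and supported where $d$ is comparable to $L$. Hence $[Q,\theta_LA^\rel\theta_L]$, whose matrix element between $f'$ and $f$ vanishes, converges strongly to $[Q,A^\rel]$.

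Now $J=\delta_\mu H_0$ and $T:=\sum_l\tau_l=\delta_jH_0$. An eigenspace of $H_0(\xi)$ in $\cG_n$ is invariant under $J(\xi)$, and $M(\xi)$ acts on it as a scalar $m\geq0$. Let $v$ be the compression of $H_0'(\xi)$ to this eigenspace. By Eq. \eqref{virial}, the compressions of $J(\xi)$ and $T(\xi)$ are $mv$ and $mv^2$. So for every eigenvector $f$ of $H_0(\xi)$,
\begin{equation}\label{Tpos}
\langle f,T(\xi)f\rangle\geq0,\quad\text{with equality only if }J(\xi)f=0 .
\end{equation}
We call $E$ a \emph{threshold} if $H_0(\xi)f=Ef$ and $J(\xi)f=0$ for some $\xi$, some $n$, and some nonzero $f\in\cG_n$. By Proposition \ref{thr:prp} of Appendix \ref{appB}, the thresholds form a countable set.

Let $\cH_\pp$ denote the closed span of the eigenvectors of $H$ \eqref{H}.

\begin{proposition}[States of zero velocity]\label{zero:prp}
Let $\psi\in\cH$ and $\psi_t:=e^{-itH}\psi$. If
\begin{equation}\label{zero}
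\lim_{t\to\infty}\|\one(N_{[ut,\infty)}>0)\psi_t\|=0\qquad\text{for all }u>0,
\end{equation}
then $\psi\in\cH_\pp$.
\end{proposition}

\begin{proof}
The vectors satisfying Eq. \eqref{zero} form a closed subspace that reduces $H$, and also $N$ in case (a). We may thus assume that $\psi$ is a regular unit vector, so that all moments of $N$ in $\psi_t$ are bounded uniformly in $t$.

\emph{Step 1: the mean stress vanishes.} Let $R$ be so large that $i[H,j_l]=\tau_l-\tau_{l+1}$ for $l\geq R$, and put $T_R:=\sum_{l>R}\tau_l$. Take a smooth compactly supported $f$ with $f(s)=s$ on $[0,1]$, and let $A_t:=\sum_{l\geq R}tf((l-R)/t)j_l$. Eq. \eqref{zero} implies that $\langle\psi_t,A_t\psi_t\rangle=o(t)$. The Heisenberg derivative of $A_t$ differs from $T_R$ by a sum of densities over $l\geq t$ with bounded coefficients, whose expectation tends to zero. Therefore
\begin{equation}\label{mean}
\lim_{t\to\infty}\frac1t\int_0^t\langle\psi_s,T_R\psi_s\rangle\,\mathrm{d}s=0 .
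\end{equation}
In particular, $T_R$ has expectation zero in every regular eigenvector of $H$.

\emph{Step 2: decomposition into clusters.} The following construction is in the spirit of the particle weights of \cite{BPS}. Take a weak-$*$ limit point, as $t\to\infty$, of the states $\frac1t\int_0^t\langle\psi_s,\cdot\,\psi_s\rangle\mathrm{d}s$ on the bounded operators of $\cH$. It is invariant under the dynamics. Let $\pi$ be its GNS representation, with cyclic vector $\Psi$. By the moment bounds, $\Psi$ lies in the closed span $\mathcal{L}$ of the ranges of the projections $\pi(\one(N\leq n))$.

Let $y=(y_0,\ldots,y_k)$ run through the product basis of $\mathcal{K}_k:=\cH\otimes\cG^{\otimes k}$. Write $|y,x\rangle\in\cH$ for the configuration consisting of $y_0$ together with the shapes $y_1,\ldots,y_k$ placed at widely separated positions $x_1<\cdots<x_k$. For $z\in\mathbb{Z}^k$ we define
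\[
e(y,z,y'):=\text{s-}\!\lim_{L\to\infty}\pi\Bigl(\sum_{x_1\geq L,\ x_{i+1}-x_i\geq L}|y,x+z\rangle\langle y',x|\Bigr).
\]
The limit exists because, for large $L$, the sum is a fixed partial isometry times a projection decreasing in $L$. These operators satisfy
\[
e(y,z,y')^*=e(y',-z,y),\qquad e(y,z,y')e(y'',z',y''')=\delta_{y',y''}\,e(y,z+z',y'''),
\]
and their products vanish for different $k$. The projections $e(y,0,y)$ add up to the identity of $\mathcal{L}$. Indeed, on the $n$-particle subspace of the chain let $D$ be the position of the first particle or the distance between two consecutive ones. Then $\sum_{c\in\mathbb{N}}\pi(\one(D=c))+\lim_L\pi(\one(D\geq L))$ is the identity of the corresponding subspace of $\mathcal{L}$, and we multiply these $n$ resolutions. It follows that
\[
\mathcal{L}\cong\bigoplus_{k\geq0}\mathcal{K}_k\otimes\mathcal{L}_k,\qquad e(y,z,y')=|y\rangle\langle y'|\otimes U_k(z),
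\]
for unitary representations $U_k$ of $\mathbb{Z}^k$ on certain spaces $\mathcal{L}_k$. We diagonalize $U_k$ over $\mathbb{T}^k$. This yields finite measures $\nu_k$ on $\mathbb{T}^k$ and density matrices $\rho_k(\xi)$ on $\mathcal{K}_k$ such that the expectation in $\Psi$ of an operator given by functions $F_k(\xi)$ on $\mathcal{K}_k$ equals $\sum_k\int\Tr(\rho_kF_k)\,\mathrm{d}\nu_k$.

For large $L$, each term of $H$ acts on a single cluster of $|y,x\rangle$. Hence $H$ acts on $\mathcal{K}_k\otimes\mathcal{L}_k$ as
\[
H^{(k)}(\xi)=H+H_0(\xi_1)+\cdots+H_0(\xi_k),
\]
each summand acting on its own tensor factor. Likewise $T_R$ acts as $T_R+T(\xi_1)+\cdots+T(\xi_k)$. The exponential series for $e^{isH}\one(N\leq n)$ converges in norm for $|s|<s_0$, with $s_0$ independent of $n$, because in case (b) $\|H^c\one(N\leq n)\|\leq C^c(n+1)\cdots(n+c)$ for $c\in\mathbb{N}$. Thus $\pi(e^{isH})$ acts as $e^{isH^{(k)}(\xi)}$ for all $s$.

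\emph{Step 3: localization of the energy.} The invariance of the state, tested on the operators $e(y,z,y')$, shows that $\rho_k(\xi)$ commutes with $e^{isH^{(k)}(\xi)}$ for $\nu_k$-almost every $\xi$. Its partial traces then commute with $H,H_0(\xi_1),\ldots,H_0(\xi_k)$, respectively. Being of trace class, they are mixtures of eigenvectors.

By Eq. \eqref{mean} and the moment bounds, $T_R$ has expectation zero in $\Psi$. The factor $\cH$ contributes zero to this expectation by Step 1, and the other factors contribute nonnegative amounts by Eq. \eqref{Tpos}. So all these amounts vanish, and for almost every $\xi$ the eigenvalues of $H_0(\xi_i)$ that occur are thresholds. Since $\rho_k(\xi)$ is supported in the tensor product of the supports of its partial traces, the identity
\[
\langle\psi,e^{isH}\psi\rangle=\sum_k\int\Tr\bigl(\rho_k(\xi)e^{isH^{(k)}(\xi)}\bigr)\,\mathrm{d}\nu_k(\xi)
\]
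shows that the spectral measure of $\psi$ is carried by the sums of an eigenvalue of $H$ and finitely many thresholds. This set is countable.
\end{proof}

\section{Asymptotic completeness}\label{sec5}
The outgoing and incoming states of the infinite chain are those in which all particles are found far to the right at large positive or negative times:
\begin{equation}\label{out}
\cH^\pm:=\Bigl\{\phi\in\cH(\mathbb{Z})\Bigm|\lim_{u\downarrow0}\limsup_{t\to\pm\infty}\|\one(N_{(-\infty,u|t|)}>0)e^{-itH_0}\phi\|=0\Bigr\}.
\end{equation}
These closed subspaces contain $\vac$, reduce $H_0$ and $N$, and do not depend on $V$. Let $I_t:\cH\otimes\cH(\mathbb{Z})\to\cH$ be the partial isometry that maps a pair of configurations to their union if the first is supported in $l<|t|^{1/2}$ and the second in $l\geq|t|^{1/2}$, and to zero otherwise.

\begin{theorem}[Asymptotic completeness]\label{main:thm}
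Let $H_0$ satisfy \textup{(H1)} and \textup{(H2)}, and let $V$ be any boundary interaction such that \textup{(a)} or \textup{(b)} holds. Then the wave operators
\begin{subequations}
\begin{equation}\label{wave}
\Omega^\pm:=\text{\textup{s-}}\!\lim_{t\to\pm\infty}e^{itH}I_t\,(e^{-itH}\otimes e^{-itH_0})
\end{equation}
exist on $\cH_\pp\otimes\cH^\pm$ and map this space unitarily onto $\cH$, with
\begin{equation}\label{intertwine}
H=\Omega^\pm\circ(H\otimes1+1\otimes H_0)\circ(\Omega^\pm)^{-1}.
\end{equation}
\end{subequations}
In particular, the scattering operator $(\Omega^+)^{-1}\Omega^-$ is unitary. Moreover, $H$ has no singular continuous spectrum.
\end{theorem}

\begin{proof}
We treat $t\to+\infty$. Reversal of time changes the signs of $\alpha$, $j$ and $j^N$, and it affects neither (H1), (H2) nor the bounds derived from (b).

\emph{Admissible velocities.} Given a regular $\Phi\in\cH\otimes\cH(\mathbb{Z})$, choose a sequence of times along which the measures $\sum_{l>0}\langle\Phi_t,N_l\Phi_t\rangle\delta_{l/t}$ converge vaguely on $(0,\infty)$. The limit $\nu$ is a finite measure. Every $u>0$ that is not an atom of $\nu$ satisfies Eq. \eqref{gap}, so that
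\[
\Phi^u:=\lim_{t\to\infty}e^{it\bH}S(ut)\Phi_t
\]
exists by Proposition \ref{dec:prp}. For $u'<u$, the operators $S(ut)$ and $S(u't)$ agree on configurations without particles in $[u't,ut]$. Hence $\|\Phi^u-\Phi^{u'}\|^2\leq4\nu([u',u])$, and the limit $\Phi^0:=\lim_{u\downarrow0}\Phi^u$ through these values of $u$ exists.

\emph{Existence.} Consider the configurations for which the particles of the first chain lie in $l<t^{1/2}$ and those of the second in $l\geq ut$. On these, $S(ut)$ coincides with $I_t(\cdot)\otimes\vac$ for large $t$. Therefore
\begin{equation}\label{SI}
\lim_{u\downarrow0}\limsup_{t\to\infty}\|S(ut)\Phi_t-(I_t\Phi_t)\otimes\vac\|=0\qquad(\Phi\in\cH_\pp\otimes\cH^+).
\end{equation}
For regular $\Phi\in\cH_\pp\otimes\cH^+$ it follows that $\Omega^+\Phi$ exists, with $(\Omega^+\Phi)\otimes\vac=\Phi^0$. By density, $\Omega^+$ exists and is isometric on the whole of $\cH_\pp\otimes\cH^+$. It intertwines the two dynamics because $(I_{t+s}-I_t)\Phi_t\to0$ for each $s$.

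\emph{Completeness.} Let $\psi\in\cH$ be regular and put $\Phi:=\psi\otimes\vac$. The vector $e^{-it\bH}\Phi^u$ is asymptotic to $S(ut)(\psi_t\otimes\vac)$. The latter has no particles in $l\geq ut$ on the first chain and none in $l<ut$ on the second. Hence $\Phi^0$ satisfies condition \eqref{zero} on the first chain and the condition in Eq. \eqref{out} on the second. So in a Schmidt decomposition $\Phi^0=\sum_kc_k\psi_k\otimes\phi_k$ with $c_k>0$, each $\psi_k$ satisfies Eq. \eqref{zero} and each $\phi_k$ belongs to $\cH^+$. By Proposition \ref{zero:prp}, $\Phi^0\in\cH_\pp\otimes\cH^+$. Since $S(ut)^2=1$, the vector $S(ut)e^{-it\bH}\Phi^u$ is asymptotic to $\psi_t\otimes\vac$. Letting $u\downarrow0$ and applying Eq. \eqref{SI} to $\Phi^0$, we find that $\Omega^+\Phi^0=\psi$. The isometry $\Omega^+$ thus has dense range, and so it is unitary.

\emph{Spectral type.} By Eq. \eqref{intertwine}, it suffices to show that $H_0$ is absolutely continuous on the $n$-particle subspace of $\cH^+$ for $n\geq1$. Put $B:=\sum_ll\mu_l$. If $\phi'$ is a finite combination of $n$-particle configurations, then (H1) gives
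\begin{equation}\label{free}
Be^{-itH_0}\phi'=e^{-itH_0}(B+tJ)\phi' .
\end{equation}
Thus $\langle J\phi',e^{-itH_0}J\phi'\rangle=O(1/|t|)$ is square integrable, and $J\phi'$ is absolutely continuous. Any singular $n$-particle vector $\phi\in\cH^+$ therefore satisfies $J\phi=0$.

Let $\chi$ be a smooth function of $x/t$ that increases from $0$ to $1$ on $[u/2,u]$, where $x$ is the position of the leftmost particle. For large $t$ one has $\chi B\chi\geq\frac14ut\,\chi M\chi$ and $[B,\chi]=O(1)$. With Eq. \eqref{free} this gives
\[
\tfrac u4\limsup_{t\to\infty}\|M^{1/2}\chi e^{-itH_0}\phi'\|^2\leq\|\phi'\|\|J\phi'\| .
\]
Letting $\phi'\to\phi$ and then $u\downarrow0$, we obtain $M\phi=0$. If $\alpha=0$ this means that $\phi=0$. Otherwise $\phi$ is stationary, and Eq. \eqref{out} forces $\phi=0$.
\end{proof}

For the $q$-bosons, the theorem leads to the following extension of the spectral decomposition in \cite{DE2}. Let $A_n:=\{\xi\in\mathbb{R}^n\mid\pi>\xi_1>\cdots>\xi_n>0\}$ and $L^2(A_0):=\mathbb{C}$.

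\begin{corollary}[$q$-Bosons]\label{qb:cor}
Theorem \ref{main:thm} holds for the $q$-boson system \eqref{qb} in each of the following situations:
\begin{itemize}
\item[(i)] $q>-1$ and $V$ is any boundary interaction commuting with $N$;
\item[(ii)] $|q|<1$, $\kappa>2$, and $V$ is any symmetric polynomial in the operators $\beta_l$, $\beta_l^*$, $q^{N_l}$ with coefficients in $\mathrm{End}(\mathfrak{k})$.
\end{itemize}
If moreover $0<q<1$, then $H$ is unitarily equivalent to
\[
\bigoplus_{n\geq0}\Bigl(H\otimes1+1\otimes\sum_{k=1}^n(\kappa+2\cos\xi_k)\Bigr)\quad\text{on}\quad\bigoplus_{n\geq0}\cH_\pp\otimes L^2(A_n,\mathrm{d}\xi).
\]
\end{corollary}

\begin{proof}
We apply Proposition \ref{qb:prp}. For $|q|<1$ the operators $\beta_l$ are bounded and $[k]\leq k$, so that $(\kappa-2)N\leq H_0\leq(\kappa+2)N$. Hence (ii) implies (b).

For $0<q<1$, it is shown in \cite[Secs.~5, 6]{DE1} that the Hall-Littlewood transform identifies the $n$-particle bulk hamiltonian with multiplication by $\sum_k(\kappa+2\cos\xi_k)$ on $L^2(\pi>\xi_1>\cdots>\xi_n>-\pi)$. It is also shown there that the wave operators relative to $q=0$ exist and act in this representation as multiplication by phases. The system at $q=0$ consists, up to a fixed shift of each position, of free lattice fermions with asymptotic velocities $-2\sin\xi_k$. So $\cH^\pm$ corresponds to the functions supported where $\mp\xi_k\in(0,\pi)$ for all $k$, and Eq. \eqref{intertwine} gives the claim.
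\end{proof}

Hypotheses (H1) and (H2) are preserved under reflection of the chain, and under site-wise tensor products of chains with the same $\alpha,\alpha'$. A junction of several such half-lines is therefore a single semi-infinite chain with a boundary interaction. In particular this holds for the infinite chain with an impurity, upon folding it at the origin. Proposition \ref{xxz:prp} of Appendix \ref{appA} now yields the following.

\begin{corollary}[Heisenberg chains]\label{xxz:cor}
Theorem \ref{main:thm} holds for the ferromagnetic XXZ chain with $\Delta\geq1$, and more generally for the chains \eqref{hecke}, on the half-line, the line, or a junction of half-lines. In a field $\kappa>0$, the perturbation $V$ may be any self-adjoint operator acting on finitely many spins. For $\kappa=0$ it may be any such operator that commutes with $N$.
\end{corollary}

\begin{remark}
The reference dynamics in Theorem \ref{main:thm} is that of the interacting infinite chain, so $\cH^\pm$ includes its moving bound states. Their classification is a separate matter, which for the Heisenberg chain is settled by the Bethe Ansatz \cite{BT,BCPS}. The XXZ chain with $0<|\Delta|<1$ is not covered by our proof, because its energy density has no definite sign.
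\end{remark}

\appendix

\section{Conservation laws of the Heisenberg chains}\label{appA}
Let $\mathfrak{h}$ have a finite basis $|0\rangle,\ldots,|k\rangle$ and let $N_l=1-|0\rangle\langle0|$ at the site $l$. For $v\geq1$ and $2\Delta:=v+v^{-1}$, let $e_l\geq0$ act on the sites $l,l+1$ by
\[
e_l|a,a\rangle=0,\qquad e_l|a,b\rangle=v^{\operatorname{sign}(a-b)}|a,b\rangle-|b,a\rangle\quad(a\neq b).
\]
These operators represent the Hecke algebra \cite{Jim}:
\[
e_l^2=2\Delta e_l,\qquad e_le_{l+1}e_l-e_l=e_{l+1}e_le_{l+1}-e_{l+1}.
\]
We consider the chain with
\begin{equation}\label{hecke}
h_l=e_l+\kappa N_l .
\end{equation}
For $v=1$ it is the $SU(k+1)$ Heisenberg ferromagnet. For $k=1$, the density $e_l$ differs by a divergence from the XXZ density $\frac12\bigl(\Delta(1-\sigma^z_l\sigma^z_{l+1})-\sigma^x_l\sigma^x_{l+1}-\sigma^y_l\sigma^y_{l+1}\bigr)$.

\begin{proposition}[Conserved energy current]\label{xxz:prp}
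The chain \eqref{hecke} satisfies \textup{(H1)} and \textup{(H2)} with $\mu_l=e_l$.
\end{proposition}

\begin{proof}
The Hecke relations imply $[e_1+e_2,[e_1,e_2]]=2(e_2-e_1)$. It follows that Eq. \eqref{cont} holds with
\[
j_l=i[e_{l-1},e_l],\qquad\tau_l=2e_{l-1}-[e_{l-2},[e_{l-1},e_l]],\qquad j^N_l=i[e_{l-1},N_l].
\]
This is the well-known conservation of the energy current, and it proves (H1). Also $\pm j^N_l\leq\varepsilon N_l+2\Delta\varepsilon^{-1}e_{l-1}$.

Put $a_l:=e_l+e_{l+1}$. In the three irreducible representations of the Hecke algebra on three sites, its eigenvalues are $0$, $2\Delta\pm1$ and $4\Delta$. With $r=2$, the density $\mu^{(2)}_l$ equals $a_l(a_l-\Delta)+2e_le_{l+2}$ up to a divergence. So the density generated by
\[
Z:=a_1(a_1-\Delta)+a_2(a_2-\Delta)+e_1e_3
\]
is $\preceq2\mu^{(2)}$, and each of the three summands of $Z$ is nonnegative.

We claim that $j_2$ and $\tau_3$ have expectation zero in every $\psi\in\ker Z$. For $\Delta>1$ this is clear, since $e_1$, $e_2$ and $e_3$ annihilate $\psi$. For $\Delta=1$ we have $e_1e_3\psi=0$, and $(a_l-1)\psi\in\ker e_l\cap\ker e_{l+1}$ for $l=1,2$. The latter means that $e_ie_{i'}\psi=-e_i\psi$ for adjacent $i,i'\in\{1,2,3\}$. Hence $\langle\psi,e_1e_2\psi\rangle$ is real and $\langle\psi,e_1e_2e_3\psi\rangle=\langle\psi,e_2\psi\rangle$, which proves the claim.

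The operators $j_2$, $\tau_3$ and $Z$ act on the finite-dimensional space $\mathfrak{h}^{\otimes4}$ and annihilate the kernel of $e_1+e_2+e_3$. By compactness of the unit sphere in the orthogonal complement of this kernel, for each $\varepsilon>0$ there is a $C$ such that $\pm j_2$ and $\pm\tau_3$ are at most $\varepsilon(e_1+e_2+e_3)+CZ$. This proves (H2).
\end{proof}

\section{Countability of the thresholds}\label{appB}
We keep the notation of Section \ref{sec4} and work on the subspace $N\leq n$. The boost operator $B=\sum_ll\mu_l$ (cf. \cite{SW}) generates the charges
\[
Q_0:=H_0,\qquad Q_{k+1}:=\delta_\mu Q_k=i[Q_k,B],\qquad\text{so that }Q_1=J .
\]
They are sums of densities and they commute with each other, by the following argument of Hokkyo \cite{Hok}. If $Q_k$ commutes with $H_0$, then it commutes with $M$, so $Q_{k+1}$ is the sum of a density. The commutator $[H_0,Q_{k+1}]=-[J,Q_k]$ commutes with $H_0$. Hence $e^{itH_0}Q_{k+1}e^{-itH_0}$ is affine in $t$ and, being bounded, constant. Thus all $Q_k$ commute with $Q_0$, and the identity $[Q_{i+1},Q_k]=\delta_\mu[Q_i,Q_k]-[Q_i,Q_{k+1}]$ completes the argument by induction on $i$.

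We also need the bound
\begin{equation}\label{growth}
\|Q_k(\xi)\|+\|Q_k'(\xi)\|\leq C^{k+1}k! .
\end{equation}
Let $c_k$ be the least constant such that $\|Q_k|y\rangle\|_{\ell^1}\leq c_kN(y)$ for all configurations $y$ with $N(y)\leq n$ particles. As an iterated commutator, $Q_{k+1}$ is a sum of terms that act on intervals of length at most $C(k+1)$, conserve $N$ and annihilate $\vac$. Splitting $y$ at all larger gaps, we reduce the estimate of $c_{k+1}$ to configurations of diameter at most $nC(k+1)$. By translation invariance we may place these at the origin, where the relevant columns of $B$ have $\ell^1$-norm $O(k+1)$. So $c_{k+1}\leq C'(k+1)c_k$. Eq. \eqref{growth} follows from Schur's test, since $Q_k$ changes $x$ by $O(k+1)$.

\begin{proposition}[Thresholds]\label{thr:prp}
Under hypothesis \textup{(H1)}, the set of thresholds is countable.
\end{proposition}

\begin{proof}
Suppose that uncountably many thresholds $E$ occur for some $n$. Choose for each of them a pair $(\xi,f)\in\mathbb{T}\times\cG_n$ as in the definition, with $\|f\|=1$. The space $\mathbb{T}\times\cG_n$ is separable. After discarding countably many pairs, we may therefore assume that no pair is isolated, and also that $m:=\alpha E+\alpha'n\neq0$. Distinct pairs close to each other have different $\xi$, since otherwise their vectors would be orthogonal.

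We first show that $Q_k(\xi)f=0$ for all $k\geq1$ and all pairs. This holds for $k=1$; assume it for some $k$. Then $f^\sharp:=Q_{k+1}(\xi)f$ lies in the kernel of $Q_k(\xi)$, so that $\langle f^\sharp,(Q_k(\tilde\xi)-Q_k(\xi))\tilde f\rangle=0$ for any other pair $(\tilde\xi,\tilde f)$. Dividing by $\tilde\xi-\xi$ and letting $(\tilde\xi,\tilde f)\to(\xi,f)$, we get $\langle f^\sharp,Q_k'(\xi)f\rangle=0$. By Eq. \eqref{virial}, $\|f^\sharp\|^2=m\langle f^\sharp,Q_k'(\xi)f\rangle=0$.

Next we transport $f$ with the boost. Put $L_s:=M^\rel(\xi+ms)$ for $0\leq s\leq1$. The operator $L_s-L_s^*$ is bounded, and the commutators $[L_s,\theta(d/R)]$ are uniformly bounded and tend strongly to zero as $R\to\infty$. Suppose that $r$ and $F$ are bounded $\cG_n$-valued functions with $\dot r=iL_sr+F$ componentwise. Differentiating $\|\theta(d/R)r\|^2$ and letting $R\to\infty$, we find that
\begin{equation}\label{energy}
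\Bigl|\frac{\mathrm{d}}{\mathrm{d}s}\|r\|^2\Bigr|\leq C\|r\|^2+2\|r\|\|F\| .
\end{equation}
The equation $\dot f_s=iL_sf_s$ with $f_0=f$ has a bounded solution, obtained as a componentwise subsequential limit of the solutions for the truncations $\theta(d/R)L_s\theta(d/R)$. By Eq. \eqref{energy}, $f_s\neq0$.

Let $r_0:=(Q_0-E)f_s$ and $r_k:=Q_kf_s$ for $k\geq1$, all operators being evaluated at $\xi+ms$. These vectors vanish at $s=0$. From Eq. \eqref{boost} and $M-m=\alpha(Q_0-E)$ we obtain
\[
\dot r_k=iL_sr_k+r_{k+1}-\alpha Q_k'r_0 .
\]
Eqs. \eqref{growth} and \eqref{energy} then give
\[
\|r_k(s)\|\leq C\int_0^s\bigl(\|r_{k+1}\|+C^{k+1}k!\,\|r_0\|\bigr)\quad\text{and}\quad\|r_k\|\leq C^{k+1}k! .
\]
Iterating $k$ times, and enlarging $C$, we arrive at
\[
\|r_0(s)\|\leq C(Cs)^k+C\sum_{i<k}(Cs)^i\int_0^s\|r_0\| .
\]
For $Cs\leq\frac12$ we let $k\to\infty$, and Gronwall's lemma shows that $r_0(s)=0$. Since $m\neq0$, the number $E$ is thus an eigenvalue of $H_0(\tilde\xi)$ for all $\tilde\xi$ in an interval, and in particular for some rational $\tilde\xi$. Only countably many $E$ have this property, which is a contradiction.
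\end{proof}

\end{document}
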